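\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{Pr}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\fnorm}[1]{\left\|#1\right\|_F}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\TD}{T_{\mathrm{Dantzig}}}
\newcommand{\TA}{T_{\mathrm{any}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Span}{span}

\begin{document}

\title{Smoothed Analysis of Dantzig's Pivot Rule for Linear Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the smoothed complexity of the simplex method with Dantzig's pivot
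rule, started at its worst vertex, up to a logarithmic factor in the exponent.
For every $n$-by-$d$ program with $\fnorm{\bar A,\bar b,\bar c}\le1$ and every
$\sigma\le1/\sqrt{nd}$, the expected number of pivots on a Gaussian
perturbation of variance $\sigma^2$ is at most $\sigma^{-O(1)}n^{O(d^{1/3})}$.
Conversely, it can be $2^{\Omega(d^{1/3})}$ when $n=2d$ and $1/\sigma$ is
polynomial in $d$. We also show that the longest monotone path in the perturbed
program has expected length at most $\sigma^{-O(1)}n^{O(d^{2/5})}$. Thus every
pivot rule has subexponential smoothed complexity.
\end{abstract}

\section{Introduction}\label{sec:intro}

Smoothed analysis was designed to explain why linear programming algorithms
run so much faster than their worst cases suggest. Spielman and
Teng~\cite{ST04} carried it out for the shadow vertex simplex method, and
Dunagan, Spielman and Teng~\cite{DST03} did so for interior point methods by
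way of Renegar's condition number. This leaves out the simplex method as it is
usually taught and implemented. Spielman and Teng asked for an analysis of the
common pivot rules, and identified the obstacle: there is no evident way to
describe the vertices such a rule visits, other than running
it~\cite[Section~6.2]{ST04}.

We analyze Dantzig's original rule. Our main result is that its expected
number of pivots, from the worst starting vertex, is at most
\[
   \sigma^{-O(1)}\; n^{O(d^{1/3})},
\]
and that the exponent $1/3$ cannot be reduced. With $2/5$ in place of $1/3$,
the upper bound holds for all pivot rules simultaneously. We know of no
earlier bound of the form $2^{o(d)}$ for Dantzig's rule, steepest edge,
greatest improvement or Bland's rule when $n=2d$, even for a program that
consists of nothing but Gaussian noise.

\subsection{The Complexity of the Simplex Method}

We consider programs of the form
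\begin{equation}\label{eqn:lp}
   \max\ c^Tx \quad\text{s.t.}\quad Ax\le b,
\end{equation}
where $A$ is an $n$-by-$d$ matrix and $n>d$. Klee and Minty~\cite{KM72} showed
that Dantzig's rule~\cite{Dan63} can take $2^d-1$ pivots when $n=2d$.
Exponential examples followed for greatest improvement~\cite{Jer73}, Bland's
rule~\cite{AC78} and steepest edge~\cite{GS79}. The randomized rules of
Kalai~\cite{Kal92} and of Matou\v{s}ek, Sharir and Welzl~\cite{MSW96} take
$2^{O(\sqrt{d\log n})}$ pivots in expectation on every program.

\subsection{Dantzig's Pivot Rule}

A \emph{basis} is a set $B\subseteq[n]$ of $d$ constraints. If the submatrix
$A_B$ is invertible, then $B$ determines the point $x(B)=A_B^{-1}b_B$, the
\emph{value} $f(B)=c^Tx(B)$ and the \emph{slacks} $s(B)=b-Ax(B)$. Its
\emph{multipliers} form the vector $y(B)\in\R^n$ that is supported on $B$ and
satisfies $A^Ty(B)=c$. The basis is \emph{feasible} if $s(B)\ge0$. Expanding
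$y(B)^Ts(C)$ shows that any two bases satisfy
\begin{equation}\label{eqn:gap}
   f(C)-f(B)=-\sum_{i\in B\setminus C}y_i(B)\,s_i(C).
\end{equation}
The \emph{distance} between $B$ and $C$ is $|B\setminus C|$. A \emph{pivot} is
an ordered pair of bases at distance one.

\begin{definition}[Monotone paths and Dantzig paths]
A \emph{monotone path} is a sequence of bases of strictly increasing value in
which consecutive bases form pivots. It is a \emph{Dantzig path} if its bases
are feasible and each pivot removes a constraint with the most negative
multiplier. We let $\TA(A,b,c)$ and $\TD(A,b,c)$ denote the largest number of
pivots in a monotone path and in a Dantzig path, respectively, or zero if there
is no such path.
\end{definition}

A perturbed program is nondegenerate with probability one. So, $\TD$ is the
number of pivots that Dantzig's rule makes from its worst starting vertex, and
$\TA$ bounds the number that any rule makes from any vertex. Monotone paths need
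not be feasible, so $\TA$ also bounds every dual simplex method, whose path is
monotone when reversed.

\subsection{Smoothed Analysis of Pivot Rules: Our Results}

We use the perturbation model of~\cite{DST03}. Data $(\bar A,\bar b,\bar c)$
with $\fnorm{\bar A,\bar b,\bar c}\le1$ and a number $0<\sigma\le1/\sqrt{nd}$
are given, and $(A,b,c)$ is obtained by adding an independent $N(0,\sigma^2)$
variable to every entry. We set $m=\min(d,n-d)$. All implicit constants are
absolute.

\begin{theorem}[Smoothed Complexity of Dantzig's Rule]\label{thm:dantzig}
For every such $\bar A,\bar b,\bar c$ and $\sigma$,
\[
   \E\left[\TD(A,b,c)\right]\ \le\ \sigma^{-O(1)}\,n^{O(m^{1/3})}.
\]
\end{theorem}

\begin{theorem}[Smoothed Complexity of Every Rule]\label{thm:any}
For every such $\bar A,\bar b,\bar c$ and $\sigma$,
\[
   \E\left[\TA(A,b,c)\right]\ \le\ \sigma^{-O(1)}\,n^{O(m^{2/5})}.
\]
\end{theorem}

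\begin{theorem}[The Exponent $1/3$ is Optimal]\label{thm:lower}
There is a constant $C_1$ with the following property. For every sufficiently
large $d$ and $n=2d$, there are data with $\fnorm{\bar A,\bar b,\bar c}=1$ such
that, for every $0<\sigma\le d^{-C_1}$,
\[
   \Prob\left[\TD(A,b,c)\ge2^{\Omega(d^{1/3})}\right]\ \ge\ 3/4 .
\]
The same lower bound holds for Bland's rule.
\end{theorem}

Thus, for $n=2d$ and $\sigma=d^{-C_1}$, the smoothed value of $\TD$ lies
between $2^{\Omega(d^{1/3})}$ and $2^{O(d^{1/3}\log d)}$. Note that the
starting vertex may depend on the perturbation, as is customary in the smoothed
analysis of local search. This makes the upper bounds independent of how the
first vertex is found. The lower bound relies on this freedom.

The cube root arises as follows. We show that a Dantzig path much longer than
$n^{O(k)}$ forces about $k^2$ independent quantities to be smaller than they
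ought to be, each by a factor of $n^{Ck}$ for a large constant $C$. For a fixed
choice of quantities, this has probability about $n^{-Ck^3}$. We also show that,
once the first vertex is chosen, only $n^{O(k^3)}$ choices need to be
considered. There are at most $n^m$ first vertices, so the union bound succeeds
when $k^3\ge m$. In the other direction, a $k$-dimensional Klee--Minty cube is
specified by $O(k^2)$ numbers of $O(k)$ bits each. Among $2^{O(k^3)}$ noisy
copies of it, one will be accurate enough.

\subsection{Organization of the Paper}

Section~\ref{sec:typical} defines typical data and proves that perturbed data
are likely to be typical. Section~\ref{sec:chains} finds triangular patterns in
any path that moves far enough. Section~\ref{sec:stalls} uses these patterns to
show that, for typical data, a path cannot make negligible progress for long.
Theorems~\ref{thm:dantzig} and~\ref{thm:any} are proved in
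Section~\ref{sec:combine}, and Theorem~\ref{thm:lower} in
Section~\ref{sec:lower}. Section~\ref{sec:open} lists open problems. We first
discuss earlier work and fix notation.

\subsection{Prior Smoothed Analyses of Linear Programming Algorithms}

The polynomial bound of~\cite{ST04} has been improved several times, most
recently by Dadush and Huiberts~\cite{DH18}, Huiberts, Lee and
Zhang~\cite{HLZ25}, and Bach and Huiberts~\cite{BH25}, who obtain
$O(\sigma^{-1/2}d^{11/4}\log^{7/4}n)$ pivots. All of these papers use the
shadow vertex rule. Dunagan, Spielman and Teng~\cite{DST03} prove that the
expected logarithm of Renegar's condition number is $O(\log(nd/\sigma))$. Their
theorem applies to the programs of Theorem~\ref{thm:lower}, which are therefore
well conditioned when $\sigma=d^{-C_1}$.

Our general plan, a union bound showing that no long sequence of steps improves
the objective by very little, comes from the smoothed analysis of local
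max-cut~\cite{ER17,ABPW17}. There the improvements are linear forms in the
random data. Here they are rational functions, whose independence itself
depends on the data. Bounding the probability of near-degeneracy through
algebraic degree is also an established technique; see~\cite{BCL08}.

\subsection{Prior Average-Case and Parameterized Analyses}

The classical average-case bounds~\cite{Bor87,Sma83} concern parametric rules
of the shadow vertex type. Kitahara and Mizuno~\cite{KM13} bound the number of
Dantzig pivots by a polynomial in the dimensions and in the ratio of the
largest to the smallest positive slack over all vertices. A perturbed program
can have exponentially many vertices, and this ratio can remain exponentially
large.

\subsection{Lower Bounds under Perturbation}

Bach and Huiberts~\cite{BH25} prove a lower bound of roughly $\sigma^{-1/2}$
for all pivot rules, using exponentially many constraints. Christ and
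Yannakakis~\cite{CY23} give superpolynomial lower bounds for policy iteration
under perturbations that preserve zeros. Bach, Black, Huiberts and
Kafer~\cite{BBHK26} observe that Bland's rule remains exponential under such
perturbations, so Theorem~\ref{thm:any} is false in that model. Our lower bound
combines a Klee--Minty cube with small multipliers, similar to that
of~\cite{KM11}, with the second moment method used for random number
partitioning~\cite{KKLO86,Cos09}.

\subsection{Notation and Basic Definitions}

We collect the data in one matrix and homogenize the primal and dual solutions:
\[
  M=\begin{pmatrix}-A&b\\ c^T&0\end{pmatrix},\qquad
  \xi(B)=\begin{pmatrix}x(B)\\1\end{pmatrix},\qquad
  \eta(B)=\begin{pmatrix}y(B)\\1\end{pmatrix}.
\]
Writing $M_i$ for the $i$th row, we have $s_i(B)=M_i\xi(B)$. The matrix has
$N=nd+n+d$ random entries. For a pivot $p=(B,B')$, we let $j(p)$ be the
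constraint in $B\setminus B'$, which we say \emph{leaves}, and we put
\begin{align*}
 \theta(p)&=|s_{j(p)}(B')|, & \xi(p)&=\xi(B'), & U(p)&=B\cup B',\\
 g(p)&=|y_{j(p)}(B)|,       & \eta(p)&=\eta(B), & I(p)&=B\cap B'.
\end{align*}
By~\eqref{eqn:gap}, a pivot of a monotone path increases the value by
$\theta(p)g(p)$.

We prove the two upper bounds together, with two choices of parameters:
\[
\begin{array}{lll}
 \text{the \emph{Dantzig setting}:} & a=\lceil m^{1/3}\rceil, & \ell=a;\\
 \text{the \emph{general setting}:} & a=\lceil m^{1/5}\rceil, & \ell=a^2.
\end{array}
\]
In both settings, we put
\[
   D=a\ell,\qquad L=n^{4\ell},\qquad H=10n^3/\sigma,\qquad
   \delta=\sigma^2n^{-C_0\ell},
\]
where $C_0$ is a sufficiently large constant. Then $a\le\ell\le n$ and
$D\ell\ge m$. There are at most $n^m$ bases, and at most $n^{2r}$ of them lie
within distance $r$ of a given one.

\section{Typical Data}\label{sec:typical}

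We call the functions $s_i(B)$ for $i\notin B$, and $y_j(B)$ for $j\in B$, the
\emph{quantities of} $B$. By Cramer's rule, each is, up to sign, a ratio of two
minors of $M$. These minors have order at most $d+1$ and avoid the zero in the
corner. We regard the gradient of a quantity with respect to the data as a
matrix of the same shape as $M$, and use the Frobenius inner product.

\begin{definition}[Regular data]
$M$ is \emph{regular} if $\fnorm M\le5$, every $A_B$ is invertible, and every
quantity of every basis has absolute value in $[e^{-H},e^H]$.
\end{definition}

\begin{definition}[Coincidence]
A sequence of quantities $F_1,\dots,F_D$ is a \emph{coincidence} at $M$ if, for
every $t$,
\[
   |F_t(M)|\ \le\ \delta\cdot
   \dist\big(\nabla F_t(M),\ \Span\{\nabla F_u(M):u<t\}\big).
\]
\end{definition}

There are too many bases for us to exclude all coincidences. We exclude those
whose bases have a short description, in the following sense.

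\begin{definition}[Near bases and accessible lists]
Let $M$ be regular. A basis $B$ is \emph{near} a list $\calB$ of bases if, for
some $\tau\ge0$, one of the following holds.
\begin{itemize}
\item[(a)] For some $\xi'\in\Span\{\xi(C):C\in\calB\}$, the set
  $Z=\{i\in[n]:|M_i\xi'|\le\tau\}$ contains $B$ and has at most $d+D$ elements.
\item[(b)] For some $\eta'\in\Span\{\eta(C):C\in\calB\}$, the set
  $Z=\{i\in[n]:|\eta'_i|\le\tau\}$ contains $[n]\setminus B$ and has at most
  $n-d+D$ elements.
\end{itemize}
A \emph{stage} chooses a basis near the current list, and appends at most $2a$
bases that lie within distance $3\ell$ of the chosen one. A list is
\emph{accessible} at $M$ if it can be obtained from a single basis in at most
$3\ell$ stages.
\end{definition}

A basis that is near a list remains near it when the list is extended.

\begin{definition}[Typical data]
$M$ is \emph{typical} if it is regular and no coincidence at $M$ consists of
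quantities of the bases of one accessible list.
\end{definition}

The goal of this section is the following lemma, together with the two
consequences of typicality in Section~\ref{ssec:consequences}.

\begin{lemma}[Data are likely typical]\label{lem:typical}
$M$ is typical with probability at least $1-3n^{-2m}$.
\end{lemma}

\subsection{Regularity and the number of accessible lists}

\begin{lemma}[Data are likely regular]\label{lem:regular}
$M$ is regular with probability at least $1-2n^{-2m}$.
\end{lemma}
\begin{proof}
As $N\le3nd$, Gaussian concentration bounds the norm of the perturbation by
$\sigma(\sqrt{3nd}+2\sqrt{nd})<4$, except with probability
$e^{-2nd}\le n^{-2m}$. In that case $\fnorm M\le5$, and the minors that define
the quantities have absolute value at most $5^{d+1}$.

There are at most $(n+1)n^m$ such minors. In any one of them, a given row lies
within $\sigma n^{-6m}$ of the span of the preceding rows with probability at
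most $n^{-6m}$. So, except with probability
$(d+1)(n+1)n^{-5m}\le n^{-2m}$, they all have absolute value at least
$(\sigma n^{-6m})^{d+1}$. Finally, $(d+1)\ln(5n^{6m}/\sigma)\le H$.
\end{proof}

Which lists are accessible depends on $M$. To take a union bound over them, we
will vary only $D$ entries of $M$ at a time. A \emph{slice} is a set of matrices
obtained by fixing all but $D$ of the $N$ entries.

\begin{lemma}[Few lists are accessible on a slice]\label{lem:slice}
For every slice, at most $n^{O(D\ell)}$ lists are accessible at some regular
point of the slice. The implicit constant does not depend on $C_0$.
\end{lemma}
\begin{proof}
There are at most $n^m\le n^{D\ell}$ choices of the first basis. It suffices to
show that a stage can extend a given list $\calB$ in $n^{O(D)}$ ways, counted
over the whole slice. An accessible list has at most $1+6a\ell\le7D$ bases.

The entries of $\det(A_C)\xi(C)$ are polynomials in $M$ of degree at most $d$.
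In case (a), write $\xi'=\sum_{C\in\calB}\lambda_C\det(A_C)\xi(C)$. The set $Z$
is determined by the signs of the $2n$ polynomials $M_i\xi'\pm\tau$. These have
degree at most $d+2$ in at most $8D+1$ variables: the free entries of $M$, the
$\lambda_C$, and $\tau$. By Fact~\ref{fact:signs}, there are $n^{O(D)}$ possible
sets $Z$. Each one of size at most $d+D$ contains at most $n^D$ bases. Case (b)
is the same, using $\det(A_C)\eta(C)$. Once the near basis is chosen, there are
$n^{O(a\ell)}=n^{O(D)}$ choices of the appended bases.
\end{proof}

\subsection{Coincidences are unlikely}

\begin{proof}[Proof of Lemma~\ref{lem:typical}]
Let $F_1,\dots,F_D$ be a coincidence at a regular $M$. Each vector
$\nabla\ln|F_t|$ has distance at least $1/\delta$ from the span of its
predecessors. These vectors therefore span a parallelepiped of volume at least
$\delta^{-D}$. By the Cauchy--Binet formula, there is a set $J$ of $D$ entries
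of $M$ such that
\begin{equation}\label{eqn:jacobian}
   \left|\det\left(\frac{\partial\ln|F_t|}{\partial M_\alpha}
   \right)_{t\le D,\ \alpha\in J}\right|\ \ge\ (\delta\sqrt N)^{-D}.
\end{equation}

Fix one of the at most $N^D$ sets $J$, and condition on the entries outside
$J$. By Lemma~\ref{lem:slice}, only $n^{O(D\ell)}$ sequences $F_1,\dots,F_D$
come from lists accessible on the resulting slice. For each sequence,
Fact~\ref{fact:volume} shows that the regular points of the slice that
satisfy~\eqref{eqn:jacobian} have volume at most $(4nH\delta\sqrt N)^D$. The
conditional density is at most $\sigma^{-D}$. Hence, the probability that $M$
is regular but not typical is at most
\[
   N^D\,n^{O(D\ell)}\left(\frac{4nH\delta\sqrt N}{\sigma}\right)^{D}
   =\left(\frac{n^{O(\ell)}\,\delta}{\sigma^2}\right)^{D}
   \le n^{-2D\ell}\le n^{-2m},
\]
provided $C_0$ is large enough. Now apply Lemma~\ref{lem:regular}.
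\end{proof}

\subsection{Two consequences of typicality}\label{ssec:consequences}

Coincidences are easy to recognize because the gradients have rank one.

\begin{lemma}[Gradients of slacks and multipliers]\label{lem:grad}
\mbox{}
\begin{itemize}
\item[(a)] For $i\notin B$, $\nabla s_i(B)=z\,\xi(B)^T$, where $z_i=1$ and $z$
  is supported on $B\cup\{i\}$.
\item[(b)] For $j\in B$, $\nabla y_j(B)=\eta(B)\,v^T$, where $M_jv=-1$ and
  $M_iv=0$ for $i\in B\setminus\{j\}$.
\end{itemize}
\end{lemma}
\begin{proof}
Let a dot denote the derivative in a direction $\dot M$. From $M_B\xi=0$ we get
$\dot x=A_B^{-1}\dot M_B\xi$. Thus
$\dot s_i=\dot M_i\xi-A_iA_B^{-1}\dot M_B\xi$, which is (a). For (b), let $v$
be the column of $A_B^{-1}$ belonging to $j$, with a zero appended. Hold $v$
fixed and differentiate the identity $\eta^TMv=0$. As $\dot\eta$ is supported
on $B$, this gives $\dot y_j=\eta^T\dot Mv$.
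\end{proof}

If a matrix $X$ is orthogonal to $\nabla F_u$ for all $u<t$, then the distance
from $\nabla F_t$ to their span is at least $|\ip{\nabla F_t}{X}|/\fnorm X$. We
use \emph{test matrices} $X$ of two forms, for which
\begin{equation}\label{eqn:tests}
   \ip{z\xi^T}{\mathbf e_iw^T}=z_i\ip{\xi}{w},\qquad
   \ip{\eta v^T}{wM_j}=\ip{\eta}{w}M_jv .
\end{equation}
Here $\mathbf e_i$ is the $i$th coordinate vector. When $M$ is regular and $w$
is a unit vector, these test matrices have norm $1$ and at most $5$,
respectively.

\begin{lemma}[Close to the span implies near]\label{lem:near}
Let $M$ be typical and let $\calB$ be a list. Let $V$ and $Y$ be the spans of
the $\xi(C)$ and of the $\eta(C)$, for $C\in\calB$. If $B$ is not near $\calB$,
then
\[
   \dist(\xi(B),V)>\tfrac{\delta}{10}\norm{\xi(B)}
   \quad\text{and}\quad
   \dist(\eta(B),Y)>\tfrac{\delta}{10}\norm{\eta(B)}.
\]
\end{lemma}
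\begin{proof}
Write $\xi=\xi(B)$ and $\eta=\eta(B)$. The list consisting of $B$ alone is
accessible. So, fewer than $D$ indices $i\notin B$ satisfy
$|s_i(B)|\le\delta\norm\xi$, since the test matrices
$\mathbf e_i\xi^T/\norm\xi$ show that $D$ such slacks would form a coincidence.
Likewise, the test matrices $\eta M_j/\norm\eta$ show that fewer than $D$
indices $j\in B$ satisfy $|y_j(B)|\le\delta\norm\eta/5$.

Suppose $\xi'\in V$ is within $\delta\norm\xi/10$ of $\xi$, and take
$\tau=\delta\norm\xi/2$. Then $|M_i\xi'-s_i(B)|\le\tau$ for all $i\in[n]$. The
set $Z$ of case (a) therefore contains $B$, and its elements satisfy
$|s_i(B)|\le\delta\norm\xi$. So, $B$ is near $\calB$. If $\eta'\in Y$ is within
$\delta\norm\eta/10$ of $\eta$, the same argument applies to case (b) with
$\tau=\delta\norm\eta/10$.
\end{proof}

\begin{definition}[Red and blue pivots]
A pivot $p$ is \emph{red} for a subspace $V\subseteq\R^{d+1}$ if
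$\theta(p)\le\delta\dist(\xi(p),V)$. It is \emph{blue} for a subspace
$Y\subseteq\R^{n+1}$ if $5g(p)\le\delta\dist(\eta(p),Y)$.
\end{definition}

Both properties are preserved when the subspace is made smaller.

\begin{lemma}[No long red or blue sequence]\label{lem:noSequence}
Let $M$ be typical, and let $p_1,\dots,p_D$ be pivots whose bases lie in one
accessible list. Then neither of the following can hold.
\begin{itemize}
\item[(a)] Every $p_t$ is red for
  $V_t=\Span\{\xi(p_u):u<t,\ j(p_t)\in U(p_u)\}$.
\item[(b)] Every $p_t$ is blue for
  $Y_t=\Span\{\eta(p_u):u<t,\ j(p_t)\notin I(p_u)\}$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $p_t=(B_t,B_t')$ and $j_t=j(p_t)$. In case (a), let $F_t=s_{j_t}(B_t')$.
Let $w$ be the unit vector along the component of $\xi(p_t)$ orthogonal to
$V_t$, and let $X=\mathbf e_{j_t}w^T$. For $u<t$, either $j_t\notin U(p_u)$ or
$w\perp\xi(p_u)$. In both cases, Lemma~\ref{lem:grad} and~\eqref{eqn:tests}
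give $\ip{\nabla F_u}{X}=0$. On the other hand,
$\ip{\nabla F_t}{X}=\dist(\xi(p_t),V_t)\ge|F_t|/\delta$. So, the $F_t$ form a
coincidence, which is impossible.

In case (b), let $F_t=y_{j_t}(B_t)$, let $w$ be the unit vector along the
component of $\eta(p_t)$ orthogonal to $Y_t$, and let $X=wM_{j_t}$. For $u<t$,
either $j_t\in B_u\setminus\{j_u\}$ or $w\perp\eta(p_u)$, so
$\ip{\nabla F_u}{X}=0$. As $|\ip{\nabla F_t}{X}|\ge5|F_t|/\delta$ and
$\fnorm X\le5$, we again have a coincidence.
\end{proof}

\section{Chains of Pivots}\label{sec:chains}

We will build the sequences of Lemma~\ref{lem:noSequence} from $\ell$ groups of
$a$ pivots each. This section, which is purely combinatorial, supplies the
groups.

\begin{definition}[Probes and chains]
A \emph{probe} is a path whose last basis is at distance $2\ell$ from its
first, and whose other bases are at smaller distance from its first. Pivots
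$p_1,\dots,p_a$ form a \emph{primal chain} if $j(p_t)\notin U(p_u)$ for all
$u<t$. They form a \emph{dual chain} if $j(p_t)\in I(p_u)$ for all $u<t$.
\end{definition}

The order of a chain need not be the order in which a path makes its pivots.
The bases of a monotone path are distinct, so every monotone path with $L$
pivots begins with a probe.

\begin{lemma}[Probes contain chains]\label{lem:chain}
In the Dantzig setting, every probe contains a primal chain. In the general
setting, if every pivot of a probe is colored red or blue, then the probe
contains a red primal chain or a blue dual chain.
\end{lemma}
\begin{proof}
Let the probe be $B_0,\dots,B_T$. Fix a time $t$ and any $a$ constraints in
$B_0\setminus B_t$. For each of them, take the last pivot up to time $t$ at
which it left. Listed from latest to earliest, these pivots form a primal
chain, because each constraint stays out of the basis from its pivot until time
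$t$. Taking $t=T$ proves the first assertion.

For the second, suppose there is no red primal chain. Let $R_t$ be the set of
constraints in $B_0\setminus B_t$ whose last departure up to time $t$ was red.
By the previous paragraph, $|R_t|\le a-1$. Let $Q$ be the set of constraints in
$B_0$ that leave at some blue pivot. As $B_0\setminus B_T\subseteq Q\cup R_T$,
\[
   |Q|\ \ge\ 2a^2-(a-1)\ >\ (a-1)(a+1).
\]

Repeat the following $a$ times. Choose the earliest blue pivot
$(B_{t-1},B_t)$ whose leaving constraint is still in $Q$. Delete from $Q$ the
leaving constraint, the entering constraint and all of $R_t$. Each round deletes
at most $a+1$ constraints, so all $a$ rounds can be performed. A constraint that
survives a round has had no blue departure up to time $t$ and is not in $R_t$,
so it lies in $B_t$. It is not the entering constraint, so it also lies in
$B_{t-1}$. The chosen pivots therefore form a blue dual chain.
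\end{proof}

\section{Stalls}\label{sec:stalls}

\begin{definition}[Stall]
A \emph{stall} is a monotone path in which every pivot satisfies
$\theta(p)g(p)\le\delta^5\norm{\xi(p)}$. In the Dantzig setting, we also require
that it be a Dantzig path and that every pivot satisfy $g(p)\ge\delta$.
\end{definition}

In this section, we prove the following deterministic statement.

\begin{lemma}[Stalls are short]\label{lem:stall}
If $M$ is typical, then every stall has at most $H^2\delta^{-2}n^{O(\ell)}$
bases.
\end{lemma}

Fix a typical $M$ and a stall. We use Lemma~\ref{lem:noSequence} twice. The
first use produces one accessible list that the stall is frequently near. The
second bounds, at each scale, the number of intervals in which the values of
the stall can accumulate.

\subsection{A stall keeps returning near one list}

\begin{lemma}[One list serves the whole stall]\label{lem:frame}
There is a list $\calB$, obtained from a single basis in fewer than $2\ell$
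stages, such that among any $L+1$ consecutive bases of the stall at least one
is near $\calB$.
\end{lemma}
\begin{proof}
Start with the list consisting of the first basis of the stall. By
Lemma~\ref{lem:near}, that basis is near the list. Suppose that some $L+1$
consecutive bases are not near the current list, and take the earliest such
run. The basis just before the run is near the list, and the run begins with a
probe.

Let $V$ and $Y$ be the spans associated with the current list in
Lemma~\ref{lem:near}. If a pivot $p$ of the probe is not red for $V$, then
$\theta(p)>\delta^2\norm{\xi(p)}/10$, and hence $g(p)<10\delta^3$. In the
Dantzig setting this is impossible, so every pivot of the probe is red. In the
general setting it makes $p$ blue for $Y$, since $\dist(\eta(p),Y)>\delta/10$
and $\delta\le1/500$. By Lemma~\ref{lem:chain}, the probe contains a red primal
chain or a blue dual chain. Append the bases of this chain to the list. This is
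a stage, as they lie within distance $2\ell+1\le3\ell$ of a near basis.

Suppose we could do this $2\ell-1$ times. Then $\ell$ of the chains would be of
the same kind. Concatenate them in the order in which they were found, to obtain
$p_1,\dots,p_D$. By the definition of a chain, the earlier pivots in the chain
of $p_t$ do not contribute to the subspace $V_t$ (for primal chains) or $Y_t$
(for dual chains) of Lemma~\ref{lem:noSequence}. That subspace is therefore
contained in the $V$ or $Y$ that was current when $p_t$ was found. This
contradicts Lemma~\ref{lem:noSequence}, so the process stops earlier.
\end{proof}

\subsection{Few intervals are crowded}

For $\epsilon>0$, an \emph{$\epsilon$-interval} is an interval
$[i\epsilon,(i+1)\epsilon)$ with $i$ an integer. It is \emph{crowded} if it
contains the values of more than $2L$ bases of the stall.

\begin{lemma}[Few crowded intervals at each scale]\label{lem:crowded}
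For every $\epsilon>0$, the number of crowded $\epsilon$-intervals is at most
$H\delta^{-2}n^{O(\ell)}$.
\end{lemma}
\begin{proof}
Let $\calB$ be the list of Lemma~\ref{lem:frame}. The bases with values in a
crowded interval are consecutive, and one of the first $L+1$ is near $\calB$.
So, in each crowded interval we may fix a probe that starts at a basis near
$\calB$. Every pivot of these probes satisfies $\theta(p)g(p)\le\epsilon$.

\medskip\noindent
\emph{Step 1: a small family of subspaces.}
The \emph{type} of a chain consists of its kind, primal or dual, and its
sequence of leaving constraints $(j_1,\dots,j_a)$. A \emph{primal stack} is a
sequence of primal chains of one type, each taken from one of the probes, with
the following property. If $p_{r,t}$ denotes the $t$th pivot of the $r$th
chain, then
\[
   p_{r,t}\text{ is red for }\Span\{\xi(p_{r',t}):r'<r\}
   \qquad\text{for all $r$ and $t$.}
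\]
A \emph{dual stack} is defined in the same way, with dual chains, blue pivots
and $\eta$.

We claim that a stack has fewer than $\ell$ chains. Suppose a primal stack has
$\ell$. Each chain can be appended to $\calB$ in one stage, so all their bases
lie in an accessible list. Order the $D$ pivots $p_{r,t}$ first by $t$ and then
by $r$. Because the chains have the same type, $j_t\notin U(p_{r',u})$ for every
$u<t$ and every $r'$. So, the only earlier pivots that contribute to the
subspace of $p_{r,t}$ in Lemma~\ref{lem:noSequence}(a) are the $p_{r',t}$ with
$r'<r$, and that lemma is contradicted. For a dual stack we have
$j_t\in I(p_{r',u})$ for $u<t$, and we use part (b).

For each type, fix a stack that cannot be extended; it may be empty. For each
primal type and each $t\le a$, form the subspace $\Span_r\{\xi(p_{r,t})\}$, and
let $\mathcal V$ be the family of all these subspaces. Define $\mathcal Y$ from
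the dual types and $\eta$. Each family has at most $an^a$ members, all of
dimension less than $\ell$.

\medskip\noindent
\emph{Step 2: every probe comes close to the family.}
Call a pivot red if it is red for every member of $\mathcal V$, and blue if it
is blue for every member of $\mathcal Y$. A red primal chain or a blue dual
chain in one of the probes would extend the stack of its type. So, by
Lemma~\ref{lem:chain}, every probe contains a pivot that is not red and that,
in the general setting, is not blue either. Choose one such pivot $p=(B,B')$ to
represent each crowded interval.

As $p$ is not red, some member of $\mathcal V$ contains a vector $\xi'$ within
$\theta(p)/\delta$ of $\xi(B')$. The set
$Z(p)=\{i\in[n]:|M_i\xi'|\le6\theta(p)/\delta\}$ satisfies
\begin{equation}\label{eqn:Z}
   Z(p)\supseteq B\cup B',\qquad
   |s_i(B')|\le11\,\theta(p)/\delta\quad\text{for } i\in Z(p).
\end{equation}
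In the general setting, some member of $\mathcal Y$ also contains a vector
$\eta'$ within $5g(p)/\delta$ of $\eta(B)$. The set
$Z^*(p)=\{i\in[n]:|\eta'_i|\le6g(p)/\delta\}$ satisfies
\begin{equation}\label{eqn:Zstar}
   Z^*(p)\supseteq[n]\setminus(B\cap B'),\qquad
   |y_i(B)|\le11\,g(p)/\delta\quad\text{for } i\in Z^*(p).
\end{equation}
Given the subspace, each of these sets is determined by the signs of $2n$
linear forms in at most $\ell$ variables, one of which is the threshold. By
Fact~\ref{fact:signs}, only $n^{O(\ell)}$ different sets occur.

\medskip\noindent
\emph{Step 3: equal sets force close values.}
Divide the representatives into $Hn^{O(\ell)}$ classes according to
$\lfloor\log_2\theta(p)\rfloor$, the set $Z(p)$ and, in the general setting,
the set $Z^*(p)$. Let $p=(B,B')$ be the earliest pivot of a class, and let
$(C,C')$ be any other. For $i\in B\setminus C'$, applying~\eqref{eqn:Z} to both
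pivots gives $|s_i(C')|\le22\,\theta(p)/\delta$.

In the general setting, applying~\eqref{eqn:Zstar} to both pivots gives
$|y_i(B)|\le11\,g(p)/\delta$ for the same indices. In the Dantzig setting, we
have instead $s_i(C')\ge0$ by feasibility and $-y_i(B)\le g(p)$ by the pivot
rule. In both settings, \eqref{eqn:gap} yields
\[
   0\ <\ f(C')-f(B)\ \le\ 242\,d\,\theta(p)g(p)/\delta^2
   \ \le\ 242\,d\,\epsilon/\delta^2 .
\]
Each class therefore represents $O(d/\delta^2)$ intervals.
\end{proof}

\subsection{Summing over the scales}

\begin{proof}[Proof of Lemma~\ref{lem:stall}]
By regularity, $|f(B)|=|b^Ty(B)|\le5de^H\le e^{2H}$, and every pivot increases
the value by at least $e^{-2H}$. Let $h=\lceil3H\rceil$, and consider the
$2^i$-intervals for $-h\le i\le h$. Two of the longest cover all the values,
and none of the shortest is crowded. Assign each value to the longest uncrowded
interval that contains it. This is one of those two, or else it is half of a
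crowded interval. By Lemma~\ref{lem:crowded}, at most
$H^2\delta^{-2}n^{O(\ell)}$ intervals are used, and each holds at most $2L$
values.
\end{proof}

\section{Combining the Analyses}\label{sec:combine}

It remains to cut a path into stalls. For Dantzig's rule, we must account for
the pivots with $g(p)<\delta$. These start at bases that are nearly optimal.

\begin{lemma}[Few bases are nearly optimal]\label{lem:nearlyOptimal}
Let $W$ be the number of feasible bases all of whose multipliers are at least
$-\delta$ if $M$ is regular, and let $W=0$ otherwise. Then $\E[W]\le2$.
\end{lemma}
\begin{proof}
Condition on $A$ and $b$. We may assume that they are part of some regular $M$.
For a feasible basis $B$, let $K_B$ be the cone generated by the rows of $A_B$.
These cones have disjoint interiors, since an objective in the interior of
$K_B$ has the unique maximizer $x(B)$, whose set of tight constraints is $B$.

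If $B$ is counted by $W$, then $\norm{c-\bar c}\le6$ and $c+v\in K_B$, where
$v=\delta\sum_{i\in B}A_i^T$ has norm at most $5\delta\sqrt d$. For such $c$,
the density $\mu$ of the objective satisfies
\[
   \mu(c)\ \le\ \exp\left(\frac{12\norm v+\norm v^2}{2\sigma^2}\right)\mu(c+v)
   \ \le\ 2\mu(c+v).
\]
So, $B$ is counted with probability at most $2\Prob[c\in K_B]$. Summing over the
feasible bases proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:dantzig} and~\ref{thm:any}]
Let $M$ be typical, and consider a monotone path. We have
$\max(1,|f(B')|)\le5\norm{\xi(B')}$ for every basis $B'$. So, a pivot
$p=(B,B')$ with $\theta(p)g(p)>\delta^5\norm{\xi(p)}$ increases $f$ by at least
$\delta^5\max(1,|f(B')|)/5$, and hence increases $\sinh^{-1}f$ by at least
$\delta^5/15$. As $|f|\le e^{2H}$, the path has $O(H/\delta^5)$ such pivots.

In the general setting, deleting these pivots cuts the path into stalls. In the
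Dantzig setting, we take a Dantzig path and also delete its pivots with
$g(p)<\delta$, of which there are at most $W$. By Lemma~\ref{lem:stall}, in
either case the number of pivots in the path is at most
\[
   \big(W+O(H/\delta^5)\big)\,H^2\delta^{-2}n^{O(\ell)} .
\]
If $M$ is not typical, a monotone path still has at most $n^m$ pivots. By
Lemmas~\ref{lem:typical} and~\ref{lem:nearlyOptimal}, the expected maximum
length is at most
\[
   H^3\delta^{-7}n^{O(\ell)}+3n^{-m}\ =\ \sigma^{-17}n^{O(\ell)} .
\]
We have $\ell=O(m^{1/3})$ in the Dantzig setting, and $\ell=O(m^{2/5})$ in the
general setting.
\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

We build a polytope with exponentially many faces that are copies of one
Klee--Minty cube. The perturbation distorts these copies differently, and we
show that on one of them the distortion nearly cancels.

\subsection{The construction}

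Let $k$ be the largest integer with $k+1000k^2(k+1)\le d$, and let $q=1000k^2$.
The variables are $x_1,\dots,x_k$ and $d-k$ further variables $w_{l,r}$. The
latter are divided into groups $l=0,\dots,k$ of sizes $q_l\in[q,2q]$. Put
$x_0=0$ and $u_l=1+x_l$ for $0\le l\le k$. The program maximizes $x_k$ subject
to
\begin{align}
   l\,(x_{l-1}-x_l)\le0,\qquad l\,(x_{l-1}+x_l)&\le l\,3^{l-k}
     &&(1\le l\le k),\label{eqn:cube}\\
   w_{l,r}\le u_l,\qquad -w_{l,r}&\le u_l
     &&(0\le l\le k,\ 1\le r\le q_l).\label{eqn:switch}
\end{align}
We call these the \emph{cube constraints} and the \emph{switch constraints}.
The data have norm $\Lambda\le d$. Dividing $A$, $b$ and $c$ by $\Lambda$
changes no vertex and no multiplier. We may therefore work with the program as
written, perturbed with standard deviation $\sigma'=\Lambda\sigma$.

We call an error \emph{negligible} if it is at most $d^{O(1)}\sigma$. By taking
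$C_1$ large, we make such errors smaller than any inverse polynomial in $d$ that
we need. With probability $1-o(1)$, the perturbation has norm at most
$3d\sigma'$, which is negligible.

A \emph{standard basis} $(\pi,\epsilon)$ contains one constraint from each pair.
We write $\pi_l=1$ if it contains the first cube constraint of level $l$, and
$\pi_l=-1$ if it contains the second. The signs $\epsilon_{l,r}$ select the
constraints $\epsilon_{l,r}w_{l,r}\le u_l$. Before the perturbation, a standard
basis has $x_l=x_{l-1}$ or $x_l=3^{l-k}-x_{l-1}$ for each $l$, and the
following facts are immediate.
\begin{itemize}
\item The entries of $A_B^{-1}$ are at most $1$ in absolute value, and
  $0\le x_l\le3^{l-k}$.
\item The cube constraints outside the basis have slack at least $3^{-k}$, and
  the switch constraints outside it have slack at least $2$.
\item The multiplier at level $l$ is $-\beta_l/l$, where
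  $\beta_l=\pi_l\pi_{l+1}\cdots\pi_k$. The switch constraints have multiplier
  zero.
\end{itemize}

Now fix $\epsilon$, and require the perturbed switch constraints that it
selects to hold with equality. The vector $(x,1)$ is a linear function of
$u=(u_0,\dots,u_k)$, so these equations have the form $w=R_\epsilon u$. The
matrix $R_\epsilon$ depends only on the noise in the switch constraints. It
differs negligibly from the matrix whose $l$th column has entries
$\epsilon_{l,r}$ in group $l$ and zeros elsewhere.

When $w=R_\epsilon u$, the noise adds to the slack of the $i$th cube constraint
the term
\begin{equation}\label{eqn:distortion}
   \big(t_i+R_\epsilon^T\gamma_i\big)^Tu .
\end{equation}
Here $\gamma_i$ is the noise in the coefficients of $w$ in that slack, and $t_i$
is the rest of its noise, written in the coordinates $u$. Substituting
$x_l=u_l-u_0$ and $1=u_0$ gives $\E\norm{t_i}^2=(2k+1)\sigma'^2$. We call
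$\epsilon$ \emph{good} if, for all $2k$ cube constraints, every entry of
$t_i+R_\epsilon^T\gamma_i$ is at most $4^{-k}$ in absolute value.

\subsection{A good face carries a long path}

\begin{lemma}[Good signs preserve the cube]\label{lem:goodFace}
Suppose that $d$ is large, the perturbation has norm at most $3d\sigma'$, and
$\epsilon$ is good. Then Dantzig's rule and Bland's rule each make at least
$2^k-1$ pivots from the basis $((1,\dots,1),\epsilon)$.
\end{lemma}
\begin{proof}
The perturbation changes the points and multipliers of the standard bases
negligibly. In particular, $|u_l|\le3$ at these points, and the switch
constraints outside the basis keep positive slack. At a basis $(\pi,\epsilon)$,
the terms~\eqref{eqn:distortion} are at most $\nu=3(k+1)4^{-k}$ in absolute
value. Solving the tight cube constraints in order shows that each $x_l$ moves
by at most $k\nu$. The other cube slacks thus change by at most
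$(2k^2+1)\nu<3^{-k}$. So, all $2^k$ bases $(\pi,\epsilon)$ are feasible and
nondegenerate, and removing the constraint of level $l$ leads to the basis in
which $\pi_l$ is reversed.

As long as some $\beta_l$ equals $1$, the most negative multiplier is at the
least such $l$. Bland's rule makes the same choice if the cube constraints are
listed first, in order of level. The pivot reverses $\beta_1,\dots,\beta_l$.
This is a binary counter, and it takes $2^k-1$ steps to go from
$\beta=(1,\dots,1)$ to $\beta=(-1,\dots,-1)$.
\end{proof}

\subsection{A good face is likely to exist}

\begin{lemma}[Some signs are likely good]\label{lem:goodExists}
With probability at least $0.81-o(1)$, some $\epsilon$ is good.
\end{lemma}
\begin{proof}
Condition on the noise in the switch constraints, assuming that it has norm at
most $3d\sigma'$. Also condition on the $t_i$, assuming that
$\sum_i\norm{t_i}^2\le60k^2\sigma'^2$. By Markov's inequality, these assumptions
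hold with probability at least $0.9-o(1)$. The $\gamma_i$ remain independent
Gaussian vectors.

Let $K=2k(k+1)$, and define $\Gamma_\epsilon,z\in\R^K$ by
\[
   \Gamma_\epsilon(i,l)=\frac{(R_\epsilon^T\gamma_i)_l}{\sigma'\sqrt{q_l}},
   \qquad z(i,l)=-\frac{(t_i)_l}{\sigma'\sqrt{q_l}} .
\]
Then $\norm z^2\le0.06$. Let $X$ be the number of $\epsilon$ for which
$\Gamma_\epsilon$ lies in the cube of side $4^{-k}$ centered at $z$. As
$\sigma'\sqrt{q_l}\le1$, all these $\epsilon$ are good. The vector
$\Gamma_\epsilon$ is a centered Gaussian whose covariance differs negligibly
from the identity. So, each $\epsilon$ is counted with probability at least
$(1-o(1))e^{-0.03}P$, where $P=(4^{-k}/\sqrt{2\pi})^K$.

Given $\epsilon$ and $\epsilon'$, let
$\rho_l=q_l^{-1}\sum_r\epsilon_{l,r}\epsilon'_{l,r}$. Up to a negligible error,
the joint covariance of $\Gamma_\epsilon$ and $\Gamma_{\epsilon'}$ is block
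diagonal, with one block
$\left(\begin{smallmatrix}1&\rho_l\\ \rho_l&1\end{smallmatrix}\right)$ for each
$(i,l)$. Discard the coordinates $\Gamma_{\epsilon'}(i,l)$ for which
$|\rho_l|=1$. The remaining blocks have eigenvalues at least $1/q$, so the
error changes the determinant by a factor of $1+o(1)$. Bounding the density by
its maximum, we find that $\epsilon$ and $\epsilon'$ are both counted with
probability at most
\[
   (1+o(1))\,P^2\prod_{l=0}^k\phi(\rho_l),\qquad
   \phi(\rho)=\begin{cases}(1-\rho^2)^{-k}&\text{if }|\rho|<1,\\
   (4^k\sqrt{2\pi})^{2k}&\text{if }|\rho|=1.\end{cases}
\]

For a uniformly random pair $(\epsilon,\epsilon')$, the $\rho_l$ are
independent, and each is an average of $q_l$ random signs. We have
$\phi(\rho_l)\le e^{2k\rho_l^2}$ when $|\rho_l|\le1/2$, and
$\phi(\rho_l)\le2^{7k^2}$ always. By Fact~\ref{fact:rademacher},
\[
   \E[\phi(\rho_l)]\ \le\ (1-4k/q)^{-1/2}+2e^{-q/8}\,2^{7k^2}\ \le\ 1+5k/q .
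\]
The product of these $k+1$ expectations is at most $e^{0.01}$. Hence,
\[
   \Prob[X>0]\ \ge\ \frac{\E[X]^2}{\E[X^2]}\ \ge\ (1-o(1))\,e^{-0.07}\ \ge\ 0.9 .
   \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Combine Lemmas~\ref{lem:goodFace} and~\ref{lem:goodExists}, and recall that
$k=\Omega(d^{1/3})$.
\end{proof}

\section{Open Problems and Conclusion}\label{sec:open}

We have not determined the exponent for arbitrary pivot rules. By
Theorems~\ref{thm:any} and~\ref{thm:lower}, it lies between $1/3$ and $2/5$,
and we conjecture that it is $1/3$. The loss occurs only in
Lemma~\ref{lem:chain}, where we need a probe of diameter about $a^2$ to find a
chain of length $a$ in one of two colors. It would already be interesting to
settle the exponent for steepest edge.

The starting vertex in Theorem~\ref{thm:lower} encodes the solution of a random
subset sum problem, and our proof gives no efficient way to find it. We do not
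know whether the exponent $1/3$ persists when the starting basis is fixed before
the perturbation, or is produced by a standard first phase. Nor do we know
whether Dantzig's rule makes polynomially many pivots when
$(\bar A,\bar b,\bar c)=0$. Theorem~\ref{thm:dantzig} gives the bound
$n^{O(d^{1/3})}$ in that case.

\appendix
\section{Polynomials and random signs}

The first fact is a weak form of Warren's theorem~\cite{War68}, in the version
that allows zero as a sign~\cite{PR93}.

\begin{fact}[Sign patterns]\label{fact:signs}
Let $P_1,\dots,P_r$ be real polynomials of degree at most $\Delta\ge1$ in $v$
variables. As $z$ ranges over $\R^v$, the vector of signs of
$P_1(z),\dots,P_r(z)$ takes at most $(O(r\Delta))^v$ values in $\{-,0,+\}^r$.
\end{fact}

\begin{fact}[Large Jacobian implies small volume]\label{fact:volume}
For $1\le t\le D$, let $F_t=P_t/Q_t$, where $P_t$ and $Q_t$ are polynomials on
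$\R^D$ of degree at most $n$. Let $\Phi=(\ln|F_1|,\dots,\ln|F_D|)$. Let $S$ be a
measurable set on which no $P_t$ or $Q_t$ vanishes, $\Phi$ takes values in
$[-H,H]^D$, and $|\det\Phi'|\ge\kappa>0$. Then the volume of $S$ is at most
$(4nH)^D/\kappa$.
\end{fact}
\begin{proof}
A point of $S$ at which $\Phi=v$ is a nonsingular solution of the $D$ equations
$P_t^2=e^{2v_t}Q_t^2$, which have degree at most $2n$. By B\'ezout's theorem,
there are at most $(2n)^D$ such points. The change of variables formula then
gives $\int_S|\det\Phi'|\le(2n)^D(2H)^D$.
\end{proof}

\begin{fact}[Averages of random signs]\label{fact:rademacher}
If $\rho$ is the average of $q$ independent uniform signs, then
$\Prob[|\rho|>1/2]\le2e^{-q/8}$, and
$\E[e^{\lambda\rho^2}]\le(1-2\lambda/q)^{-1/2}$ for $0\le\lambda<q/2$.
\end{fact}
\begin{proof}
We have $\E[e^{t\rho}]=\cosh(t/q)^q\le e^{t^2/(2q)}$, and the first bound
follows from Markov's inequality. For the second, let $G$ be an independent
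standard Gaussian. Then
$\E[e^{\lambda\rho^2}]=\E[e^{\sqrt{2\lambda}\,G\rho}]\le\E[e^{\lambda G^2/q}]
=(1-2\lambda/q)^{-1/2}$.
\end{proof}

\end{document}
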